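\documentclass{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newcommand{\OO}{\mathcal{O}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\EE}{\mathrm{E}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\two}{\mathbf{2}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\eps}{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}

\numberwithin{equation}{section}

\begin{document}
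\title{Roots of polynomial congruences to prime moduli over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For an irreducible polynomial $f$ of degree at least $2$, the fractions $\nu/p$ with $p$ prime and $f(\nu)\equiv 0 \bmod p$ are conjectured to be equidistributed. Over $\ZZ$ this is known for quadratic $f$. We prove the corresponding statement for $f$ of any degree over every number field of unit rank at least $2$, with prime elements ordered by Weil height. We also obtain equidistribution for the primes in almost every box, and we determine the joint distribution of the roots. The proof uses the fact that ordering by height averages over a few unit multiples of each modulus. To profit from this short average we prove a finitary form of measure rigidity, in which the subspace theorem carries positive entropy from very fine scales to bounded ones.
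\end{abstract}
\maketitle

\section{Introduction}
Let $K$ be a number field, let $Q$ be a positive integer and let $\OO=\OO_K[1/Q]$. The main case is $Q=1$.
\begin{itemize}
\item We write $S$ for the set of places of $K$ which are infinite or divide $Q$, and $r=\#S-1$ for the rank of $\OO^\times$. The absolute value $|x|_v$ is the factor by which $x$ scales Haar measure on $K_v$.
\item The norm and the Weil height of a non-zero $m \in \OO$ are
\[
\Nm m=\#(\OO/m\OO)=\prod_{v\in S}|m|_v, \qquad H(m)=\prod_{v \in S}\max\{1,|m|_v\}.
\]
\item We put $K_S=\prod_{v\in S}K_v$ and $\TT=K_S/\OO$. This is a compact group, and a torus if $Q=1$. Its Haar probability measure is $\lambda$.
\item For $\bs\in\RR^S$ we put $|\bs|=\sum_v s_v$, $\|\bs\|=\max_v|s_v|$ and $B(\bs)=\{x\in K_S : |x|_v\le e^{s_v} \text{ for all } v \in S\}$.
\item The average over a finite set $A$ is denoted by $\EE_A$ or $\EE_{a\in A}$.
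\end{itemize}

Throughout, $f\in\OO[T]$ is irreducible over $K$ and has degree at least $2$. A \emph{root modulo $m$} is a class $\nu\in\OO/m\OO$ with $f(\nu)=0$. It defines a point $\nu/m\in\TT$.

For $\OO=\ZZ$, Hooley \cite{hooley} showed that these points are equidistributed when $m$ runs over all positive integers. The same is expected when $m$ runs over the primes, that is,
\begin{equation}\label{conj}
\sum_{p\le X}\ \sum_{\substack{\nu \bmod p\\ f(\nu)\equiv 0}} e^{2\pi i h\nu/p}=o\Big(\frac{X}{\log X}\Big)
\end{equation}
for every integer $h\neq0$. Duke, Friedlander and Iwaniec \cite{dfi} proved \eqref{conj} for quadratic $f$ of negative discriminant, and T\'oth \cite{toth} for the remaining quadratic $f$. In higher degree \eqref{conj} is a well-known open problem, see \cite[\S1]{ks} and \cite[\S6]{ms}. Hooley's theorem has been extended by Kowalski and Soundararajan \cite{ks}, Zehavi \cite{zehavi} and C.~Wang \cite{cwang}, but his method rests on the Chinese Remainder Theorem and needs composite moduli. The quadratic results rest on a parametrization of the roots by binary quadratic forms. Welsh \cite{welsh} has generalized the parametrization to all degrees, but this has not led to \eqref{conj}.

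The question makes sense over any $\OO$, with the prime elements ordered by height. We answer it in every degree as soon as $r \ge 2$.

\begin{theorem}\label{thmprimes}
Suppose that $r\ge2$. Let $\mathcal{P}(X)$ be the set of pairs $(\pi,\nu)$, where $\pi$ is a prime element of $\OO$ with $H(\pi)\le X$ and $\nu$ is a root of $f$ modulo $\pi$. For every continuous function $\varphi$ on $\TT$,
\[
\lim_{X\to\infty}\EE_{(\pi,\nu)\in\mathcal{P}(X)}\,\varphi\Big(\frac{\nu}{\pi}\Big)=\int_\TT\varphi\,d\lambda .
\]
\end{theorem}

The theorem applies to the ring of integers of every number field of degree at least $5$, of every totally real cubic field and of every quartic field with a real place. It also applies to $\ZZ[1/6]$. We know of no earlier equidistribution theorem for prime moduli, over any number field, which covers polynomials of arbitrary degree.

A principal prime ideal of norm at most $X$ has about $(\log X)^r$ generators of height at most $X$, and our proof depends on them. They do not force equidistribution by themselves. For the polynomial $T-1$ the points $1/\pi$ concentrate at $0$, exactly as they do over $\ZZ$ (see \S\ref{secjoint}). A box of volume about $X$, on the other hand, contains a bounded number of generators of a typical prime that it meets. We can treat almost all such boxes.

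\begin{theorem}\label{thmboxes}
Suppose that $r\ge2$. Let $\mathcal{P}(\bs)$ be the set of pairs $(\pi,\nu)$, where $\pi\in B(\bs)$ is a prime element of $\OO$ and $\nu$ is a root of $f$ modulo $\pi$. Let $\Sigma_X=\{\bs\in\RR_{\ge0}^S: |\bs|=\log X\}$. For every continuous function $\varphi$ on $\TT$,
\[
\lim_{X\to\infty}\frac{1}{\operatorname{vol}\Sigma_X}\int_{\Sigma_X}\Big|\EE_{(\pi,\nu)\in\mathcal{P}(\bs)}\,\varphi\Big(\frac{\nu}{\pi}\Big)-\int_\TT\varphi\,d\lambda\Big|^2d\bs=0 .
\]
\end{theorem}

Both theorems are deduced in \S\ref{secapp} from the results of \S\ref{secmain}, which apply to any set of moduli that is not too sparse.

\subsection{Actions of units and previous work}
Averages over unit multiples have been useful in other problems about primes. Over $\mathbb{F}_q[T]$ they amount to allowing non-monic polynomials, as in the work of Pollack \cite{pollack} and of Gorodetsky and Sawin \cite{gs} on twin primes. In our problem, replacing $m$ by $m/u$ multiplies the point $\nu/m$ by $u$, so we are led to the action of $\OO^\times$ on $\TT$.

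We fix multiplicatively independent units $u_1,\ldots,u_r$, write $\Gamma$ for the group they generate, and put
\[
\Gamma_L=\{u_1^{n_1}\cdots u_r^{n_r}: 0\le n_j<L\}.
\]
We call $\OO$ \emph{minimal} if there is no proper subfield $K'\subset K$ for which $\OO_{K'}[1/Q]$ has unit rank $r$. If $\OO$ is minimal and $r\ge2$, then every $\Gamma$-ergodic measure other than $\lambda$ has zero entropy. This is due to Rudolph \cite{rudolph} and Johnson \cite{johnson} for the circle, and to Einsiedler and Lindenstrauss \cite{el} in general.

Now let $\mu$ be a measure which is not invariant, but has dimension at least $\delta$ at some fine scale, where $\lambda$ is given dimension $1$. The usual consequence of measure rigidity is that suitable dilates of $\mu$, or their averages, approach a measure $\mu_\infty$ with
\begin{equation}\label{partial}
\mu_\infty\ge\delta\lambda .
\end{equation}
Results of this type were obtained by Einsiedler, Lindenstrauss, Michel and Venkatesh \cite[\S1.7]{elmv}, in effective form by Bourgain, Lindenstrauss, Michel and Venkatesh \cite{blmv} and Z.~Wang \cite{zwang}, and recently by Burton and Juschenko \cite{bj}. For roots of congruences we only have $\delta\le1/2$, so \eqref{partial} is not enough. Moreover, no dimension bound below $1$ on $\mu$ alone can give $\mu_\infty=\lambda$ for the averages, as a construction of Usuki \cite{usuki} shows.

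\subsection{Main results}\label{secmain}
We first show that \eqref{partial} improves to $\mu_\infty=\lambda$ when the dimension bound holds for all the dilates of $\mu$. For a fractional ideal $\fa$ of $\OO$ let $\TT_\fa=K_S/\fa$. We again write $\lambda$ for its Haar probability measure, and we let $V(\bs)$ be the image of $B(-\bs)$ in $\TT_\fa$.

\begin{theorem}\label{thmrigid}
Suppose that $\OO$ is minimal and $r\ge2$. Let $0<\delta<1$, let $L_i\to\infty$ be integers, and let $\mu_i$ be Borel probability measures on $\TT_\fa$. Assume that for every fixed $C$ we have
\begin{equation}\label{hyp}
\mu_i(y+V(\bs))\le\exp\big(-\delta|\bs|+o(L_i)\big)
\end{equation}
uniformly for $y\in\TT_\fa$, $0\le|\bs|\le L_i$ and $\|\bs\|\le CL_i$. Then $\EE_{u\in\Gamma_{L_i}}u_*\mu_i$ converges weakly to $\lambda$.
\end{theorem}

Because of the term $o(L_i)$, the hypothesis says nothing about bounded scales. It also survives restriction to a set of measure $e^{-o(L_i)}$, and this is what lets us pass from all moduli to primes.

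For $C\ge1$, let $\mathcal{R}_C(X)$ be the set of pairs $(m,\nu)$, where $m\in\OO$ is non-zero, $\Nm m\le X$, $H(m)\le X^C$, and $\nu$ is a root of $f$ modulo $m$. The next theorem does not require $\OO$ to be minimal.

\begin{theorem}\label{thmsets}
Suppose that $r\ge2$. Let $\chi$ be a non-trivial character of $\TT$, let $C\ge1$ and $\theta,\eps\in(0,1]$, and put $L=\lfloor\theta\log X\rfloor$. There is $c>0$ such that, for all large $X$ and every $\mathcal{E}\subseteq\mathcal{R}_C(X)$ with $\#\mathcal{E}\ge X^{1-c}$,
\[
\EE_{u\in\Gamma_L}\Big|\EE_{(m,\nu)\in\mathcal{E}}\,\chi\Big(\frac{u\nu}{m}\Big)\Big|^2\le\eps .
\]
\end{theorem}

Since $\mathcal{E}$ is arbitrary, we obtain information about individual roots. Let $\mathcal{G}(\fm,X)$ be the set of generators of height at most $X$ of a non-zero principal ideal $\fm$.

\begin{corollary}\label{corind}
In the setting of Theorem~\ref{thmsets}, there is $c>0$ for which the following hold.
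\begin{enumerate}
\item All but $O(X^{1-c})$ pairs $(m,\nu)\in\mathcal{R}_1(X)$ satisfy $|\EE_{u\in\Gamma_L}\chi(u\nu/m)|\le\eps$.
\item All but $O(X^{1-c})$ pairs $(\fm,\nu)$, where $\fm$ is a non-zero principal ideal of norm at most $X$ and $\nu$ is a root of $f$ modulo $\fm$, satisfy $|\EE_{m\in\mathcal{G}(\fm,X)}\chi(\nu/m)|\le\eps$.
\end{enumerate}
\end{corollary}

The proof of Theorem~\ref{thmrigid} has three steps.

First, we attach to a measure $\mu$, a point $x$ and a vector $\bs$ a number $\rho(\bs,x)\in[0,1]$, which records how strongly $\mu$ concentrates on $x+V(\bs)$. The hypothesis bounds $\rho$ away from $1$ when $|\bs|$ is very large. A component of zero entropy in the limit would make $\rho$ close to $1$, with positive probability, for bounded $|\bs|$. To connect the two ranges we show in Lemma~\ref{lemadd} that the concentrations for $\bs_1,\ldots,\bs_k$ add up, provided that $\xi_1+\cdots+\xi_k=0$ has few solutions with $\xi_i\in\OO\cap B(\bs_i)$.

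Second, we count these solutions (Lemma~\ref{lemcount}). For $k=2$ the product formula gives a bound which loses only a constant. For larger $k$ we use a theorem of Evertse \cite{evertse}, a consequence of the subspace theorem. It applies to many more configurations, but loses a small power each time it is used.

Third, we compare the scales (Proposition~\ref{propscales}). Their number is unbounded, so we cannot afford Evertse's theorem at each one. We arrange the vectors $\bs$ along a Sierpi\'nski triangle, on which the case $k=2$ shows that $\rho$ has bounded total variation across the scales. We then use Evertse's theorem only where $\rho$ varies noticeably. Following entropy along a tree of scales is familiar from the work of Hochman and Shmerkin \cite{hs}. The combinatorial facts that we need are proved in Appendix~\ref{appcomb}.

To deduce Theorem~\ref{thmsets} we verify \eqref{hyp}, which is elementary. If $\nu/m$ is close to a fraction $a/q$, then $t=q\nu-am$ is small and $m$ divides the non-zero number $q^{\deg f}f(t/q)$, so the divisor bound applies.

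\subsection{Further results}
Hrushovski \cite{hrushovski} raised the question of the joint equidistribution of $\nu/p,\nu^2/p,\ldots,\nu^{\deg f-1}/p$, and Kitaoka \cite{kitaoka} has made conjectures on the joint distribution of the different roots of $f$ modulo a split prime. A version of the first question for all moduli is treated in \cite[Thm.~2.1]{ks}. We determine the limiting distribution in both situations when $r \ge 2$. Here $\psi$ is the standard character of $K_S$ and $\OO^\vee$ is the inverse different, see \S\ref{secboxes}.

\begin{theorem}\label{thmjoint}
Suppose that $r\ge2$. Let $K_1/K$ be a finite extension and let $\alpha_1,\ldots,\alpha_d\in\OO_{K_1}[1/Q]$. Consider the pairs $(\pi,\fP)$, where $\pi$ is a prime element of $\OO$ with $H(\pi)\le X$ and $\fP$ is a prime of $K_1$ above $\pi$ with residue field $\OO/\pi\OO$. Let $\nu_j\in\OO/\pi\OO$ be the residue of $\alpha_j$ modulo $\fP$. As $X\to\infty$, the distribution of $(\nu_1/\pi,\ldots,\nu_d/\pi)$ converges to the Haar probability measure of the group
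\[
Y=\Big\{x\in\TT^d:\ \psi\Big(\sum_j h_jx_j\Big)=1\text{ for all }h_1,\ldots,h_d\in\OO^\vee\text{ with }\sum_jh_j\alpha_j\in K\Big\}.
\]
In particular, $Y=\TT^d$ if $1,\alpha_1,\ldots,\alpha_d$ are linearly independent over $K$.
\end{theorem}

The ring $\ZZ[1/6]$ gives a statement about ordinary congruences.

\begin{theorem}\label{thmint}
Let $f\in\ZZ[T]$ be irreducible of degree at least $2$, let $h\ne0$ be an integer and let $\theta,\eps\in(0,1]$. Put $L=\lfloor\theta\log X\rfloor$. There is $c>0$ such that all but $O(X^{1-c})$ pairs $(m,\nu)$, where $1\le m\le X$, $\gcd(m,6)=1$ and $\nu$ is a root of $f$ modulo $m$, satisfy
\[
\Big|\sum_{0\le a,b<L}e^{2\pi ih2^a3^b\nu/m}\Big|\le\eps L^2 .
\]
\end{theorem}

\subsection{Discussion}
We do not prove \eqref{conj} itself, and the method says nothing when $r\le1$. In rank one there are many invariant measures of positive entropy, and Theorem~\ref{thmrigid} fails. The averaging over associates in Theorem~\ref{thmprimes} and over boxes in Theorem~\ref{thmboxes} is essential to the argument, so we cannot treat one prescribed box such as a cube. Finally, the proofs use compactness and the subspace theorem. They give no rate of convergence and no value for $c$.

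\section{Preliminaries}
Implied constants may depend on $K$, $Q$, $\fa$, $f$ and $u_1,\ldots,u_r$. We write $t_+=\max\{t,0\}$. Inequalities between vectors, and the maximum $\vee$ and minimum $\wedge$, are taken coordinatewise. The vectors $\one$ and $\two$ have all coordinates equal to $1$ and $2$ respectively.

\subsection{Boxes and characters}\label{secboxes}
For $x\in K_S^\times$ put $\log x=(\log|x|_v)_{v\in S}$. By the unit theorem, $\log\Gamma$ is a lattice in the hyperplane $|\bs|=0$. The boxes are symmetric, and for $u\in\OO^\times$ we have
\[
B(\bs)+B(\bs)\subseteq B(\bs+\two),\qquad uB(\bs)=B(\bs+\log u),\qquad uV(\bs)=V(\bs-\log u).
\]
We abbreviate $B(\ell\one/(r+1))$ and $V(\ell\one/(r+1))$ to $B_\ell$ and $V_\ell$. Thus a suitable unit multiple of $B(\bs)$ lies between $B_{|\bs|-O(1)}$ and $B_{|\bs|+O(1)}$. We use the following standard facts freely. The last two reduce to the case of $B_\ell$ on multiplying by a unit.
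\begin{itemize}
\item If $\bs\le\bt$, then $B(\bt)$ is covered by $O(e^{|\bt|-|\bs|})$ translates of $B(\bs)$.
\item If $|\bs|\ge0$, then $\#(\OO\cap B(\bs))\asymp e^{|\bs|}$.
\item If $|\bs|\ge0$, then $\TT_\fa$ is covered by $O(e^{|\bs|})$ translates of $V(\bs)$, and so $\lambda(V(\bs))\gg e^{-|\bs|}$.
\end{itemize}

For $K=\QQ$ let $\psi(x)=\exp(2\pi i(x_\infty-\sum_{p\mid Q}\{x_p\}_p))$, where $\{\cdot\}_p$ is the $p$-adic fractional part. In general let $\psi$ be the composition of this character with $\Tr_{K/\QQ}$. The characters of $\TT_\fa$ are the maps $x\mapsto\psi(\xi x)$, where $\xi$ runs over the fractional ideal $\fa^\vee=\{\xi\in K:\psi(\xi\fa)=1\}$.

\begin{lemma}\label{lemdir}
Let $k\ge0$, $y_1,\ldots,y_k\in\TT_\fa$ and $t\ge0$. There is a non-zero $q\in\OO\cap B_{kt+O_k(1)}$ with $qy_j\in V_t$ for all $j$.
\end{lemma}
\begin{proof}
Cover $\TT_\fa^k$ by $O_k(e^{kt})$ translates of $(V_{t+2(r+1)})^k$. If $C$ is large in terms of $k$, then $\OO\cap B_{kt+C}$ has two distinct elements $q',q''$ for which $(q'y_j)_j$ and $(q''y_j)_j$ lie in the same translate. Take $q=q'-q''$.
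\end{proof}

\begin{lemma}\label{lemgen}
Let $X$ be large and let $\fm$ be a non-zero principal ideal of norm at most $X$. A generator $m$ of $\fm$ lies in $\mathcal{G}(\fm,X)$ if and only if $\log m$ lies in the convex set
\[
\Omega=\Big\{\by\in\RR^S:\ |\by|=\log\Nm\fm,\ \sum_v(y_v)_+\le\log X\Big\}.
\]
This set has diameter $O(\log X)$, and $\#\mathcal{G}(\fm,X)\asymp(\log X)^r$.
\end{lemma}
\begin{proof}
The first claim is the definition of $H$. As $|\by|\ge0$ on $\Omega$, we have $\|\by\|\le\log X$ there. Put $t=\log\Nm\fm$ and let $\by=t\one/(r+1)+\mathbf{z}$, where $|\mathbf{z}|=0$ and $\|\mathbf{z}\|\le(\log X)/(2r+2)$. If $t\ge\frac12\log X$ then $\by\ge0$, and otherwise $\sum_v(y_v)_+\le t+\frac12\log X$. In both cases $\by\in\Omega$, so $\Omega$ contains an $r$-dimensional ball of radius $\gg\log X$. The vectors $\log m$ form a translate of the lattice $\log\OO^\times$, and each occurs once for every root of unity in $K$. The count follows.
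\end{proof}

\subsection{Measure rigidity}
\begin{theorem}[Einsiedler and Lindenstrauss]\label{thmel}
Suppose that $\OO$ is minimal and $r\ge2$. If $\mu\neq\lambda$ is a $\Gamma$-invariant ergodic probability measure on $\TT_\fa$, then every $u\in\Gamma$ has zero entropy with respect to $\mu$.
\end{theorem}
\begin{proof}
By \cite[Thm.~1.1]{el}, this conclusion holds for every totally irreducible, not virtually cyclic action of $\ZZ^r$ by automorphisms of a solenoid. We check the hypotheses. The group $\TT_\fa$ is a solenoid, since its dual $\fa^\vee$ embeds in $K$. The action is faithful and $r\ge2$, so it is not virtually cyclic. Let $\Gamma'\subseteq\Gamma$ have finite index. By minimality $\QQ(\Gamma')=K$, and $\Gamma'$ contains a positive power of $1/Q$. Hence $\ZZ[\Gamma']$ has finite index in $\OO$, and every non-zero $\Gamma'$-invariant subgroup of $\fa^\vee$ has finite index. Dually, every proper closed $\Gamma'$-invariant subgroup of $\TT_\fa$ is finite, which is total irreducibility.
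\end{proof}

\begin{lemma}\label{lemzero}
Let $\mu$ be a $u_1$-invariant probability measure of zero entropy on $\TT_\fa$, and let $\eta>0$. For every sufficiently large real $t$ there are a vector $\bt\ge0$ with $|\bt|=t$ and an open set $G$ with $\mu(G)\ge1/2$, such that $G$ is covered by at most $e^{\eta t}$ translates of $V(\bt)$.
\end{lemma}
\begin{proof}
Choose $C\ge1$ so large that $B=B(-C\one)$ satisfies $(u_1B-B)\cap\fa=\{0\}$. Let $\mathcal{A}$ be a finite Borel partition of $\TT_\fa$ with $A-A\subseteq V(C\one)$ for all $A\in\mathcal{A}$, and let $\mathcal{A}_n=\bigvee_{j=0}^nu_1^{-j}\mathcal{A}$. If $x,y$ lie in the same atom of $\mathcal{A}_n$, then $u_1^j(x-y)$ has a lift $z_j\in B$ for $0\le j\le n$, and $z_{j+1}=u_1z_j$ by the choice of $C$. Hence $x-y\in V(n\mathbf{h}+C\one)$, where $\mathbf{h}=0\vee\log u_1\neq0$.

Take $n=\lceil t/|\mathbf{h}|\rceil$ and $\bt=t\mathbf{h}/|\mathbf{h}|$. Each atom of $\mathcal{A}_n$ lies in the interior of a translate of $V(\bt)$. The Shannon entropy of $\mathcal{A}_n$ is $o(t)$, so by Markov's inequality the atoms of measure at least $e^{-\eta t}$ have total measure $1-o(1)$. Let $G$ be the union of the corresponding interiors.
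\end{proof}

\subsection{Sums of \texorpdfstring{$S$}{S}-integers}
The height of a point $(x_1:\cdots:x_k)\in\mathbb{P}^{k-1}(K)$ is $\prod_v\max_i|x_i|_v$, where $v$ runs over all places of $K$. The following is \cite[Thm.~1]{evertse}.

\begin{theorem}[Evertse]\label{thmev}
Let $k\ge2$, $C>0$ and $0\le d<1$. Only finitely many points of $\mathbb{P}^{k-1}(K)$ have coordinates $x_1,\ldots,x_k\in\OO$ such that $x_1+\cdots+x_k=0$, no proper non-empty subsum vanishes, and
\[
\Nm x_1\cdots\Nm x_k\le C\cdot H(x_1:\cdots:x_k)^d .
\]
\end{theorem}

\subsection{Words and triangles}\label{secwords}
Let $W_n=\{1,2,3\}^n$ be the set of words of length $n$, and let $\be_1,\be_2,\be_3$ be the standard basis of $\RR^3$. For $\omega\in W_n$ put
\[
\bb(\omega)=\sum_{i=1}^n2^{-i}\be_{\omega_i}.
\]
A \emph{triangle of level $n$} is a set $\Delta(\bb)=\{\by\in\RR^3:\by\ge\bb,\ |\by|=1\}$ with $\bb\in2^{-n}\ZZ_{\ge0}^3$ and $|\bb|<1$. Its \emph{side} is $1-|\bb|$. The triangles $\Delta(\bb(\omega))$ have side $2^{-n}$ and form the $n$-th stage of the Sierpi\'nski triangle. We say that $\Delta(\bb)$ \emph{contains} $\omega\in W_n$ if $\bb\le\bb(\omega)$.

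A set $I\subseteq W_n$ is \emph{spread} if every triangle of level $n$ and side $x$ contains at most $2^nx$ elements of $I$. The \emph{content} $\kappa(A)\in[0,1]$ of $A\subseteq W_n$ is the least sum of the sides in a family of triangles of level $n$ which together contain all elements of $A$. For $F\colon W_n\to[0,1]$ we put
\[
\kappa(F)=\int_0^1\kappa(\{F>t\})\,dt .
\]
If $\omega\in W_j$ with $j\le n$, then $F_\omega$ is the function $\omega'\mapsto F(\omega\omega')$ on $W_{n-j}$, and $A_\omega=\{\omega':\omega\omega'\in A\}$. The next proposition is proved in Appendix~\ref{appcomb}.

\begin{proposition}\label{propcomb}
\leavevmode
\begin{enumerate}
\item For every $F\colon W_n\to[0,1]$ there is a spread set $I$ with $2^{-n}\sum_{\omega\in I}F(\omega)\ge\kappa(F)$.
\item For every $\theta>0$ there is $M\ge1$ such that every $F\colon W_M\to[0,1]$ satisfies
\[
\frac1M\sum_{j=0}^{M-1}\EE_{\omega\in W_j}\EE_{W_{M-j}}\big(F_\omega-\kappa(F_\omega)\big)_+\le\theta\big(\kappa(F)-\EE_{W_M}F\big).
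\]
\end{enumerate}
\end{proposition}

\section{Proof of Theorem~\ref{thmrigid}}
Since $r\ge2$, we may fix three places in $S$ and regard $\be_1,\be_2,\be_3$ as the corresponding basis vectors of $\RR^S$. For $|\bs|>0$ and $\omega\in W_n$ we put
\[
\bs[\omega]=\bs-|\bs|\,\bb(\omega).
\]
Then $\bs[\omega]\le\bs$, $|\bs[\omega]|=2^{-n}|\bs|$ and $\bs[\omega][\omega']=\bs[\omega\omega']$.

\subsection{Fundamental inequality}
Let $\mu$ be a Borel probability measure on $\TT_\fa$. For $|\bs|>0$ and $x\in\TT_\fa$ define
\[
P_\bs(x)=\max\{1,\ e^{|\bs|}\mu(x+V(\bs))\},\qquad\rho(\bs,x)=\frac{\log P_\bs(x)}{|\bs|}\in[0,1].
\]
Let $Z(\bs_1,\ldots,\bs_k)\ge1$ be the number of solutions of $\xi_1+\cdots+\xi_k=0$ with $\xi_i\in\OO\cap B(\bs_i)$. No implied constant in this section depends on $\mu$.

\begin{lemma}\label{lemadd}
Suppose that $\bs_i\le\bs$ and $|\bs_i|>0$ for $1\le i\le k$, and let $Z=Z(\bs_1,\ldots,\bs_k)$. Then
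\[
\int\Big(\sum_{i=1}^k|\bs_i|\rho(\bs_i,x)-|\bs|\rho(\bs,x)-\log Z\Big)_+d\mu(x)\ll_k1 .
\]
\end{lemma}
\begin{proof}
Since $(\log t)_+\le t$, it is enough to prove
\begin{equation}\label{ratio}
\int\frac{P_{\bs_1}\cdots P_{\bs_k}}{P_\bs}\,d\mu\ll_kZ .
\end{equation}
Fix a positive integer $D$ with $D\fa^\vee\subseteq\OO$, and a large constant $C$. Fix a Schwartz--Bruhat function $w\ge0$ on $K_S$ such that $w\ge1$ on $B(C\one)$ and $\hat w$ is supported in $D^{-1}B(-C\one)$. Such a function is obtained by dilating any non-negative one which exceeds $1$ at the origin and has compactly supported Fourier transform. Choose $a_i\in K_S^\times$ with $\log a_i=\bs_i+O(1)$, and put
\[
w_i(x)=\sum_{a\in\fa}w(a_i(x+a)),\qquad g_i(y)=1+e^{|\bs_i|}\int w_i(z-y)\,d\mu(z).
\]
If $C$ is large enough, then $w_i\ge1$ on $V(\bs_i-\two)$. Hence $g_i(y)\ge P_{\bs_i}(x)$ whenever $y\in x+V(\bs)$. By Poisson summation, the Fourier coefficients of $g_i$ are $O(1)$ and are supported on those $\xi\in\fa^\vee$ with $D\xi\in B(\bs_i)$. Therefore
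\begin{equation}\label{orth}
\int g_1\cdots g_k\,d\lambda\ll_kZ .
\end{equation}
Let $V'=V(\bs+\two)$. If $y\in x+V'$ then $y+V'\subseteq x+V(\bs)$, so $P_\bs(x)\ge e^{|\bs|}\mu(y+V')$. It follows that
\[
\frac{P_{\bs_1}(x)\cdots P_{\bs_k}(x)}{P_\bs(x)}\le\frac{1}{e^{|\bs|}\lambda(V')}\int_{x+V'}\frac{g_1(y)\cdots g_k(y)}{\mu(y+V')}\,d\lambda(y).
\]
We integrate with respect to $d\mu(x)$ and interchange the integrals. The integral over $x$ cancels the denominator $\mu(y+V')$, and the points $y$ where it vanishes contribute nothing. As $e^{|\bs|}\lambda(V')\gg1$, \eqref{ratio} follows from \eqref{orth}.
\end{proof}

\subsection{Counting linear relations}
\begin{lemma}\label{lemcount}
\leavevmode
\begin{enumerate}
\item If $|\bs|>0$ and $a,b$ are distinct letters, then $Z(\bs[a],\bs[b])\ll1$.
\item Let $n\ge1$ and $\eta>0$, and let $\ell$ be large in terms of $n$ and $\eta$. If $|\bs|=2^n\ell$ and $I\subseteq W_n$ is spread, then $Z((\bs[\omega])_{\omega\in I})\le e^{\eta\ell}$.
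\end{enumerate}
\end{lemma}
\begin{proof}
In the first part $Z$ counts the points of $\OO$ in $B(\bs[a]\wedge\bs[b])$, and $|\bs[a]\wedge\bs[b]|=0$.

For the second part put $\eta_1=2^{-n-1}\eta$ and $\bt_\omega=\bs[\omega]-\eta_1\ell\be_1$. We claim that, for large $\ell$,
\begin{equation}\label{relation}
\sum_{\omega\in I}\xi_\omega=0,\qquad\xi_\omega\in\OO\cap B(\bt_\omega)
\end{equation}
has only the zero solution. Granting this, cover each $B(\bs[\omega])$ by $O(e^{\eta_1\ell})$ translates of $B(\bt_\omega-\two)$. Each product of such translates contains at most one of the solutions counted by $Z$. Since $\#I\le2^n$, we obtain $Z\ll_ne^{\eta\ell/2}$, which suffices.

Suppose that \eqref{relation} has a non-zero solution. Let $J$ be a minimal non-empty subset of its support on which the sum vanishes, and let $k=\#J$, so that $2\le k\le2^n$. From now on $\omega$ runs over $J$. The triangle $\Delta(\bigwedge\bb(\omega))$ contains $J$, so its side is at least $2^{-n}k$. This says that $|\bigvee\bs[\omega]|\ge k\ell$, and hence
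\[
\Big|\bigvee\bt_\omega\Big|\ge k\ell-\eta_1\ell\ge\sum|\bt_\omega|+\eta_1\ell .
\]
Let $\by_\omega=\log\xi_\omega\le\bt_\omega$. Since $\bigvee\bt_\omega-\bigvee\by_\omega\le\sum(\bt_\omega-\by_\omega)$, we deduce that
\begin{equation}\label{join}
\Big|\bigvee\by_\omega\Big|\ge\sum\log\Nm\xi_\omega+\eta_1\ell .
\end{equation}
Let $\mathfrak{g}$ be the ideal generated by the $\xi_\omega$. The height of the projective point $(\xi_\omega)$ is $H=\exp(|\bigvee\by_\omega|)/\Nm\mathfrak{g}$. As the class group is finite, we may rescale this point to have coordinates $x_\omega\in\OO$ with $\Nm x_\omega\ll\Nm\xi_\omega/\Nm\mathfrak{g}$. Put $\Pi=\prod\Nm x_\omega$. From $\Nm\xi_\omega\le e^\ell$ and \eqref{join} we have
\[
1\le\Pi\ll_ne^{k\ell},\qquad H\gg_ne^{\eta_1\ell}\,\Pi .
\]
Thus $\Pi\ll_nH^{k/(k+\eta_1)}$. By Theorem~\ref{thmev}, $H$ is bounded in terms of $n$ and $\eta$. This contradicts $H\gg_ne^{\eta_1\ell}$ when $\ell$ is large.
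\end{proof}

\subsection{Comparison of scales}
The following proposition is the heart of the argument. It says that no moment of $\rho$ is noticeably larger for small $|\bs|$ than for large $|\bs|$, however many scales lie in between.

\begin{proposition}\label{propscales}
Let $p\ge2$ be an integer and let $0<\eps\le1$. There are $M\ge1$ and $\ell_0>0$ with the following property. Let $\mu$ be a Borel probability measure on $\TT_\fa$, let $n\ge M$, and let $|\bs|\ge2^n\ell_0$. Put
\[
\Phi_j(\mu)=\EE_{\omega\in W_j}\int\rho(\bs[\omega],x)^p\,d\mu(x),\qquad c_k=\frac{2(M-k)}{M(M+1)},
\]
so that $c_0+\cdots+c_{M-1}=1$. Then
\begin{equation}\label{scales}
\sum_{k=0}^{M-1}c_k\Phi_{n-k}(\mu)\le\sum_{k=0}^{M-1}c_k\Phi_{M-1-k}(\mu)+\eps .
\end{equation}
\end{proposition}
\begin{proof}
Let $\theta=\eps/(12p)$ and let $M$ be given by the second part of Proposition~\ref{propcomb}. Put $C_M=3^{M+2}$ and $\eta=\theta/(pC_M^2)$.

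We first treat $M$ consecutive scales. Let $|\bt|=2^M\ell$ with $\ell\ge\ell_0$. For $x\in\TT_\fa$ write $\rho_\omega=\rho(\bt[\omega],x)$, and let $F$ be the function $\omega\mapsto\rho_\omega$ on $W_M$. We claim that, if $\ell_0$ is large enough, there is a measurable function $E=E(x)\ge0$ with $\int E\,d\mu\ll_M1/\ell$ such that for all $j<M$, all $\omega\in W_j$ and all letters $a\ne b$,
\begin{align}
\rho_\omega&\ge\tfrac12(\rho_{\omega a}+\rho_{\omega b})-E,\label{ruleone}\\
\rho_\omega&\ge\kappa(F_\omega)-\theta\eta-E.\label{ruletwo}
\end{align}
Indeed, apply Lemma~\ref{lemadd}, with $\bt[\omega]$ in place of $\bs$, to each pair $\bt[\omega a],\bt[\omega b]$ and to each family $(\bt[\omega\omega'])_{\omega'\in I}$ with $I\subseteq W_{M-j}$ spread. By Lemma~\ref{lemcount}, $\log Z$ is $O(1)$ for the pairs and at most $\theta\eta\ell$ for the families. Let $\ell E$ be the sum of all these $O_M(1)$ integrands and a suitable constant. Then \eqref{ruleone} holds, and
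\[
\rho_\omega\ge2^{j-M}\sum_{\omega'\in I}F_\omega(\omega')-\theta\eta-E
\]
for all spread $I$ simultaneously. The first part of Proposition~\ref{propcomb} now gives \eqref{ruletwo}.

Fix $x$, and put
\[
d_\omega=\rho_\omega-\tfrac13(\rho_{\omega1}+\rho_{\omega2}+\rho_{\omega3}),\qquad d=\rho_\emptyset-\EE_{W_M}F=\sum_{j=0}^{M-1}\EE_{\omega\in W_j}d_\omega,\qquad d^*=d+2ME .
\]
Let $R_\omega$ be the difference between the largest and the smallest of $\rho_{\omega1},\rho_{\omega2},\rho_{\omega3}$. Using the two largest in \eqref{ruleone}, we find that $d_\omega+E\ge R_\omega/6\ge0$. Hence $d+ME\ge0$, and for $\omega\in W_j$ we have $d_\omega+E\le3^j(d+ME)$ and
\[
|\rho_{\omega a}-\rho_\omega|\le R_\omega+|d_\omega|\le7\cdot3^j(d+ME)+E .
\]
Summing along paths from the empty word, we obtain
\begin{equation}\label{osc}
|\rho_\omega-\rho_{\omega'}|\le C_Md^*
\end{equation}
for all words $\omega,\omega'$ of length at most $M$. We now estimate
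\[
\Lambda=\frac1M\sum_{j=0}^{M-1}\EE_{\omega\in W_j}\EE_{W_{M-j}}\big(F_\omega^p-\rho_\omega^p\big).
\]

Suppose first that $d^*\ge\eta$. We use $F_\omega^p-\rho_\omega^p\le p(F_\omega-\rho_\omega)_+$, then \eqref{ruletwo} and the second part of Proposition~\ref{propcomb}, and finally \eqref{ruletwo} for the empty word. This gives
\[
\Lambda\le p\theta\big(\kappa(F)-\EE_{W_M}F\big)+p(\theta\eta+E)\le p\theta(d+\theta\eta+E)+p(\theta\eta+E)\le3p\theta d^*+2pE .
\]
Suppose next that $d^*<\eta$. Since every $d_{\omega'}$ is at least $-E$, we have $\EE_{W_{M-j}}F_\omega-\rho_\omega\le ME$. Expanding $t^p$ to second order about $\rho_\omega$ and using \eqref{osc}, we get
\[
\Lambda\le pME+p^2(C_Md^*)^2\le pME+p\theta d^* .
\]
In both cases
\begin{equation}\label{onestep}
\Lambda\le3p\theta d+8pME .
\end{equation}

We integrate \eqref{onestep} with respect to $\mu$ and average over $\bt=\bs[\omega]$ with $\omega\in W_i$, where $0\le i\le n-M$. Write $\Phi_j=\Phi_j(\mu)$, and let $h_j\in[0,1]$ be defined like $\Phi_j$ but with exponent $1$. We obtain
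\[
\frac1M\sum_{j=0}^{M-1}(\Phi_{i+M}-\Phi_{i+j})\le3p\theta(h_i-h_{i+M})+O_{p,M}\Big(\frac{1}{2^{n-M-i}\ell_0}\Big).
\]
Now sum over $i$. The right hand side is at most $3p\theta M+O_{p,M}(1/\ell_0)$. The left hand side telescopes to
\[
\frac1M\sum_{j=0}^{M-1}\sum_{k=0}^{M-j-1}(\Phi_{n-k}-\Phi_{M-1-k})=\frac{M+1}{2}\sum_{k=0}^{M-1}c_k(\Phi_{n-k}-\Phi_{M-1-k}).
\]
Since $6p\theta=\eps/2$, this proves \eqref{scales} once $\ell_0$ is large enough.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thmrigid}}
Let $\bar\mu_i=\EE_{u\in\Gamma_{L_i}}u_*\mu_i$. Passing to a subsequence, we may assume that $\bar\mu_i$ converges to a measure $\mu_\infty$, which is $\Gamma$-invariant. By Theorem~\ref{thmel} and the ergodic decomposition,
\[
\mu_\infty=(1-\gamma)\lambda+\gamma\mu^*,
\]
where $0\le\gamma\le1$ and $\mu^*$ is an average of invariant measures for which $u_1$ has zero entropy. Entropy commutes with such averages, so $u_1$ has zero entropy for $\mu^*$ too. Suppose, for a contradiction, that $\gamma>0$.

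Choose $p\ge2$ with $(1-\delta)^p\le\gamma/10$, and let $M$ and $\ell_0$ be given by Proposition~\ref{propscales} with $\eps=\gamma/10$. Choose $0<\eta<1/2$ with $(1-2\eta)^p\ge3/4$, and then fix a large $\ell\ge\ell_0$. For $0\le k<M$, let $\bt_k$ and $G_k$ be given by Lemma~\ref{lemzero} for $\mu^*$, $\eta$ and $t=2^k\ell$.

We have $u_*\mu_i(y+V(\bt))=\mu_i(u^{-1}y+V(\bt+\log u))$. So by \eqref{hyp} there are positive numbers $A_i=o(L_i)$ such that
\begin{equation}\label{dilates}
u_*\mu_i(y+V(\bt))\le\exp(-\delta|\bt|+A_i)
\end{equation}
whenever $u\in\Gamma_{L_i}$, $0\le|\bt|\le L_i$ and $\|\bt\|\le L_i$. Choose integers $n=n_i\to\infty$ with $A_i=o(2^n)$ and $2^n=o(L_i)$. We apply Proposition~\ref{propscales} with $\bs=2^n\ell\be_1$ to each of the measures $u_*\mu_i$, $u\in\Gamma_{L_i}$. By \eqref{dilates} we have $\rho(\bs[\omega],x)\le1-\delta+o(1)$ for all words of length less than $M$. Hence
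\begin{equation}\label{upper}
\sum_{k=0}^{M-1}c_k\,\EE_{u\in\Gamma_{L_i}}\Phi_{n-k}(u_*\mu_i)\le\frac{\gamma}{5}+o(1).
\end{equation}

For a lower bound, let $k<M$, $\omega\in W_{n-k}$ and $t=2^k\ell=|\bs[\omega]|$. Choose $w\in\Gamma$ with $\bt_k-\log w=\bs[\omega]+O(1)$. Then $wG_k$ is covered by $O(e^{\eta t})$ translates of $V(\bs[\omega]+\two)$. Let $\mu$ be any probability measure. The translates of $\mu$-measure less than $e^{-2\eta t}$ have total measure $O(e^{-\eta\ell})$, which is at most $\gamma/10$ as $\ell$ is large. On the remaining translates we have $\rho(\bs[\omega],x)\ge1-2\eta$. Thus
\[
\int\rho(\bs[\omega],x)^p\,d\mu(x)\ge\frac34\Big(\mu(wG_k)-\frac{\gamma}{10}\Big).
\]
We take $\mu=u_*\mu_i$ and average over $u$. Since $\|\log w\|\ll2^n\ell=o(L_i)$, the sets $w^{-1}\Gamma_{L_i}$ and $\Gamma_{L_i}$ differ in $o(L_i^r)$ elements. As $G_k$ is open, we have, uniformly in $\omega$,
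\[
\EE_{u\in\Gamma_{L_i}}u_*\mu_i(wG_k)=\bar\mu_i(G_k)+o(1)\ge\mu_\infty(G_k)-o(1)\ge\frac{\gamma}{2}-o(1).
\]
So the left hand side of \eqref{upper} is at least $3\gamma/10-o(1)$. This contradiction shows that $\mu_\infty=\lambda$. \qed

\section{Proof of Theorem~\ref{thmsets}}
\subsection{A divisor estimate}
\begin{lemma}\label{lemdiv}
Fix $C,C'\ge1$. Uniformly for non-zero $q\in\OO$ with $H(q)\le X^{C'}$ and for $-\log X\le\ell\le\log X$,
\[
\#\{(m,\nu)\in\mathcal{R}_C(X):\ q\nu/m\in V_\ell\}\le X^{1+o(1)}e^{-\ell}.
\]
\end{lemma}
\begin{proof}
We sort the pairs by the vector $\by=(\lceil\log|m|_v\rceil)_v$. It satisfies $\|\by\|\ll\log X$ and $|\by|\le\log X+O(1)$, so there are $X^{o(1)}$ classes, and we fix one of them. Lift $\nu$ to $\OO$. If $q\nu/m\in V_\ell$, then there is $a\in\OO$ with
\[
t=q\nu-am\in\OO\cap B\Big(\by-\frac{\ell}{r+1}\one\Big).
\]
There are $O(Xe^{-\ell})$ possible values of $t$. The element $q^{\deg f}f(t/q)$ of $\OO$ is congruent to $q^{\deg f}f(\nu)$ modulo $m$, so $m$ divides it. It is non-zero because $f$ has no root in $K$, and its norm is $X^{O(1)}$. By the divisor bound there are $X^{o(1)}$ possible ideals $m\OO$ for each $t$, and each has $O(1)$ generators in our class. Finally, $f$ is separable, so by Hensel's lemma it has $O(1)$ roots modulo any prime power. Hence it has at most $X^{o(1)}$ roots modulo $m$.
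\end{proof}

\subsection{Non-concentration}\label{secnoncon}
Choose a subfield $K_0\subseteq K$ of least degree such that $\OO_0=\OO_{K_0}[1/Q]$ has unit rank $r$. Then $\OO_0$ is minimal. Let $k=[K:K_0]$. The case $k>1$ is needed for CM fields. The field $K_0$ also has $r+1$ places which are infinite or divide $Q$, so each lies below exactly one place in $S$, and we index them by $S$. The absolute value of $K_v$ restricts to the $k$-th power of that of $K_{0,v}$.

Let $\fa=\OO_0^\vee$ and $\TT^0=K_{0,S}/\fa$. We mark the boxes and the standard character attached to $K_0$ and $\fa$ with a superscript $0$. Write $\chi(x)=\psi(h_1x)$ with $0\ne h_1\in\OO^\vee$, and extend $h_1$ to a basis $h_1,\ldots,h_k\in\OO^\vee$ of $K$ over $K_0$. Put $\tau_j(x)=\Tr_{K/K_0}(h_jx)$. The map $\tau=(\tau_1,\ldots,\tau_k)$ is a $K_{0,S}$-linear isomorphism from $K_S$ to $K_{0,S}^k$. It carries $\OO$ onto a subgroup of $\fa^k$ of some finite index $D$. In particular each $\tau_j$ induces an $\OO_0$-linear map $\TT\to\TT^0$. The character $\psi^0$ descends to a non-trivial character of $\TT^0$, and $\chi=\psi^0\circ\tau_1$. From now on implied constants may depend on the $h_j$.

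For $x\in\TT$ and real $t$ we have
\begin{equation}\label{isogeny}
\tau_j(x)\in V_t^0\text{ for all }j\quad\Longrightarrow\quad Dx\in V_{kt-O(1)}.
\end{equation}
Indeed, lift $x$ to $K_S$ and write $\tau(x)=a+z$ with $a\in\fa^k$ and $z\in(B^0_{-t})^k$. Then $\tau^{-1}(Da)\in\OO$ and $D\tau^{-1}(z)\in B_{-kt+O(1)}$.

\begin{proposition}\label{propnoncon}
Fix $C\ge1$. Uniformly for $y\in\TT^0$, $0\le|\bs|\le\log X$ and $\|\bs\|\le C\log X$,
\[
\#\{(m,\nu)\in\mathcal{R}_C(X):\ \tau_1(\nu/m)\in y+V^0(\bs)\}\le X^{1+o(1)}e^{-|\bs|/(2k)}.
\]
\end{proposition}
\begin{proof}
Put $\ell=|\bs|$ and $t=\ell/(2k)$. Choose $u\in\OO_0^\times$ with $\|\log u\|\ll_C\log X$ and $uV^0(\bs)\subseteq V^0_{\ell-O(1)}$. By Lemma~\ref{lemdir} there is a non-zero $q_1\in\OO_0\cap B^0_{\ell/2+O(1)}$ with $q_1uy\in V^0_{\ell/2}$. For each pair that we are counting, the point $x=\nu/m$ satisfies
\[
\tau_1(q_1ux)\in V^0_{\ell/2-O(1)}.
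\]
Applying Lemma~\ref{lemdir} again, we find a non-zero $q_2\in\OO_0\cap B^0_{(k-1)t+O(1)}$, depending on $x$, such that $\tau_j(q_2q_1ux)\in V^0_t$ for $2\le j\le k$. Since $\ell/2-(k-1)t=t$, we also have $\tau_1(q_2q_1ux)\in V^0_{t-O(1)}$. By \eqref{isogeny},
\[
qx\in V_{kt-O(1)},\qquad q=Dq_2q_1u .
\]
There are $O(e^{(k-1)t})$ possible values of $q$, each of height $X^{O_C(1)}$. By Lemma~\ref{lemdiv}, each accounts for at most $X^{1+o(1)}e^{-kt}$ pairs. The total is at most $X^{1+o(1)}e^{-t}$.
\end{proof}

\subsection{Conclusion of the proof of Theorem~\ref{thmsets}}
Choose $g\ge1$ with $u_j^g\in\OO_0^\times$ for all $j$. Define $\Gamma'_{L'}$ using the units $u_j^g$, with $L'=\lfloor(\theta/g)\log X\rfloor$. Apart from $O(L^{r-1})$ elements, $\Gamma_L$ is the disjoint union of the sets $w\Gamma'_{L'}$ with $w\in\Gamma_g$. Each of the finitely many characters $x\mapsto\chi(wx)$ is non-trivial. We may therefore assume that $u_1,\ldots,u_r\in\OO_0^\times$.

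If the theorem is false, then there are $X_i\to\infty$ and $\mathcal{E}_i\subseteq\mathcal{R}_C(X_i)$ with $\#\mathcal{E}_i\ge X_i^{1-o(1)}$ for which the mean square exceeds $\eps$. Let $L_i=\lfloor\theta\log X_i\rfloor$. Let $\mu_i$ be the distribution on $\TT^0$ of $\tau_1(\nu/m)-\tau_1(\nu'/m')$, where $(m,\nu)$ and $(m',\nu')$ are independent and uniform in $\mathcal{E}_i$. By Proposition~\ref{propnoncon}, applied with $(m',\nu')$ fixed, these measures satisfy \eqref{hyp} with $\delta=1/(2k)$. Theorem~\ref{thmrigid} for $\OO_0$ gives
\[
\EE_{u\in\Gamma_{L_i}}\Big|\EE_{(m,\nu)\in\mathcal{E}_i}\chi\Big(\frac{u\nu}{m}\Big)\Big|^2=\EE_{u\in\Gamma_{L_i}}\int\psi^0(ux)\,d\mu_i(x)\longrightarrow0,
\]
which is a contradiction. \qed

\section{Applications}\label{secapp}
\subsection{Proof of Corollary~\ref{corind}}
Sort the pairs which violate the first part according to the quadrant containing $\EE_{u\in\Gamma_L}\chi(u\nu/m)$, and let $\mathcal{E}$ be the largest class. If it is non-empty, then $|\EE_{u\in\Gamma_L}\EE_{\mathcal{E}}\chi(u\nu/m)|>\eps/2$. By the Cauchy--Schwarz inequality and Theorem~\ref{thmsets}, with $\eps^2/4$ in place of $\eps$, we have $\#\mathcal{E}<X^{1-c}$ for large $X$.

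For the second part, apply the first with $\eps/2$ and a small $\theta$. Discard the $O(X^{1-c})$ pairs $(\fm,\nu)$ for which $(m,\nu)$ is exceptional for some $m\in\mathcal{G}(\fm,X)$. For any other pair, partition the set of all generators of $\fm$ into tiles $\{m/u:u\in\Gamma_L\}$. On a tile contained in $\mathcal{G}(\fm,X)$, the average of $\chi(\nu/m)$ has absolute value at most $\eps/2$. If a tile meets both $\mathcal{G}(\fm,X)$ and its complement, then its image under $\log$ lies within $O(L)$ of the boundary of the convex set $\Omega$ of Lemma~\ref{lemgen}. Such tiles contain $O(L(\log X)^{r-1})=O(\theta\,\#\mathcal{G}(\fm,X))$ elements in total. Taking $\theta$ small in terms of $\eps$ completes the proof. \qed

\subsection{Proof of Theorem~\ref{thmprimes}}
Apply the Chebotarev Density Theorem to the compositum of the Hilbert class field of $K$ and the splitting field of $f$. It shows that there are $\gg X/\log X$ principal prime ideals of norm at most $X$ modulo which $f$ has a root. By Lemma~\ref{lemgen}, each pair consisting of such an ideal and a root gives $\asymp(\log X)^r$ elements of $\mathcal{P}(X)$. For a non-trivial character $\chi$ and $0<\eps\le1$, the second part of Corollary~\ref{corind} therefore gives
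\[
\big|\EE_{(\pi,\nu)\in\mathcal{P}(X)}\chi(\nu/\pi)\big|\le\eps+O(X^{-c}\log X).
\]
Linear combinations of characters are dense in $C(\TT)$, so the theorem follows. \qed

\subsection{Proof of Theorem~\ref{thmboxes}}
We may again take $\varphi$ to be a non-trivial character $\chi$. Let $|\bs|=\log X$. Every principal ideal whose norm is at most a small constant times $X$ has a generator in $B(\bs)$, so $\#\mathcal{P}(\bs)\gg X/\log X$. Put $U(\bs)=\EE_{(\pi,\nu)\in\mathcal{P}(\bs)}\chi(\nu/\pi)$. The map $\pi\mapsto\pi/u$ shows that
\[
U(\bs-\log u)=\EE_{(\pi,\nu)\in\mathcal{P}(\bs)}\chi(u\nu/\pi).
\]
If $\bs\in\Sigma_X$ then $\mathcal{P}(\bs)\subseteq\mathcal{R}_1(X)$. So for fixed $\theta$, Theorem~\ref{thmsets} gives $\EE_{u\in\Gamma_L}|U(\bs-\log u)|^2=o(1)$ uniformly on $\Sigma_X$. Translating $\Sigma_X$ by a vector of length $O(\theta\log X)$ within its hyperplane changes the mean value of $|U|^2$ by $O(\theta)$. Hence the mean value of $|U|^2$ over $\Sigma_X$ is $O(\theta)+o(1)$, and we let $\theta$ tend to $0$. \qed

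\subsection{Proof of Theorem~\ref{thmjoint}}\label{secjoint}
Let $h_1,\ldots,h_d\in\OO^\vee$. Lift the $\nu_j$ to $\OO$, and put $\alpha=\sum_jh_j\alpha_j$ and $b=\sum_jh_j\nu_j\in\OO^\vee$. By Pontryagin duality, the character of $\TT^d$ defined by the $h_j$ is trivial on $Y$ exactly when $\alpha\in K$. So we must show that the average of $\psi(b/\pi)$ tends to $1$ if $\alpha\in K$, and to $0$ otherwise.

As in the proof of Theorem~\ref{thmprimes}, there are $\gg X/\log X$ primes $\fP$ involved, and each occurs in $\asymp(\log X)^r$ pairs. We may discard the finitely many $\fP$ which divide the different of $K$. For the others, $b-\alpha$ has positive valuation at $\fP$.

Suppose that $\alpha\notin K$, and let $g\in\OO[T]$ be a non-zero scalar multiple of its minimal polynomial over $K$. Since $\OO^\vee=\OO+\pi\OO^\vee$, there is $\nu\in\OO$ with $b-\nu\in\pi\OO^\vee$. Then $\psi(b/\pi)=\psi(\nu/\pi)$ and $\nu\equiv\alpha\bmod\fP$. So $\nu$ is a root of $g$ modulo $\pi$ which depends only on $\fP$. Each pair $(\pi\OO,\nu)$ arises from at most $[K_1:K]$ primes $\fP$. The second part of Corollary~\ref{corind}, for the polynomial $g$ and the character $\psi$, shows that the average tends to $0$.

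Suppose now that $\alpha\in K$. The $\alpha_j$ are integral over $\OO$, so $\alpha\in\OO^\vee$. Hence $b-\alpha\in\pi\OO^\vee$ and $\psi(b/\pi)=\psi(\alpha/\pi)$. Fix $\eps>0$. The pairs with $\Nm\pi<X^{1-\eps}$ have proportion $o(1)$. For the others $|\pi|_v\ge\Nm\pi/H(\pi)\ge X^{-\eps}$ for all $v\in S$. By Lemma~\ref{lemgen}, the proportion of pairs with $X^{-\eps}\le|\pi|_v\le X^\eps$ for some $v\in S$ is $O(\eps)$ for large $X$. In all remaining pairs $|\pi|_v>X^\eps$ for every $v\in S$, so that $\psi(\alpha/\pi)=1+o(1)$. Letting $\eps$ tend to $0$, we see that the average tends to $1$. \qed

\subsection{Proof of Theorem~\ref{thmint}}
Take $K=\QQ$, $Q=6$, $u_1=2$, $u_2=3$ and $\chi(x)=\psi(hx)$. A positive integer $m$ coprime to $6$ has $\Nm m=H(m)=m$ and $\OO/m\OO=\ZZ/m\ZZ$. For every integer $n$ we have $\psi(n/m)=e^{2\pi in/m}$. The theorem is thus contained in the first part of Corollary~\ref{corind}. \qed

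\appendix
\section{Content in the Sierpi\'nski triangle}\label{appcomb}
We prove Proposition~\ref{propcomb}, with the notation of \S\ref{secwords}. For $A\subseteq W_n$ let $\sigma(A)=3^{-n}\#A$. For a triangle $\Delta$ of level $n$, let $\sigma(\Delta)$ be the proportion of words in $W_n$ that it contains. Put $\beta=\log3/\log2\in(1,2)$.

The condition defining spread sets is the one that appears in the matroid of Ardila and Billey \cite{ab}, and the first lemma is the usual uncrossing argument for such conditions.

\begin{lemma}\label{lemmax}
If $I$ is maximal among the spread subsets of $A\subseteq W_n$, then $\#I\ge2^n\kappa(A)$.
\end{lemma}
\begin{proof}
Call a triangle of side $x$ \emph{tight} if it contains exactly $2^nx$ elements of $I$. Every $\omega\in A$ lies in a tight triangle. If $\omega\in I$ we may take $\Delta(\bb(\omega))$, and otherwise this follows from maximality.

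Suppose that two tight triangles $\Delta(\bb)$ and $\Delta(\bb')$ share an element of $I$. Their intersection is then the triangle $\Delta(\bb\vee\bb')$. Since $I$ is spread, the number of elements of $I$ in $\Delta(\bb\wedge\bb')$ is at least
\[
2^n\big((1-|\bb|)+(1-|\bb'|)-(1-|\bb\vee\bb'|)\big)=2^n(1-|\bb\wedge\bb'|),
\]
so this triangle is tight as well. Hence the maximal tight triangles cover $A$ and share no elements of $I$. The sum of their sides is $2^{-n}\#I$.
\end{proof}

\begin{lemma}\label{lemmass}
A triangle $\Delta$ of side $x$ has $\sigma(\Delta)\le x^\beta$. Consequently $\kappa(A)\ge\sigma(A)^{1/\beta}$ for all $A\subseteq W_n$.
\end{lemma}
\begin{proof}
We use induction on the level, the case of level $0$ being trivial. Let $\Delta=\Delta(\bb)$ have level $n$, and put $x_i=2(x-(\frac12-b_i)_+)_+$. The words $\omega$ for which $\Delta$ contains $i\omega$ are those in a triangle of level $n-1$ and side $x_i$, and there are none if $x_i=0$. For $i\ne j$ we have $x_i+x_j\le2x$. This is clear if one term vanishes, and otherwise it follows from $1-b_i-b_j\ge x$.

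Assume that $x_1\ge x_2\ge x_3$. The function $(t+1)^\beta-t^\beta$ is increasing and equals $2$ at $t=1$, so $x_1^\beta+2x_2^\beta\le(x_1+x_2)^\beta$. Therefore
\[
\sigma(\Delta)\le\tfrac13(x_1^\beta+x_2^\beta+x_3^\beta)\le\tfrac13(2x)^\beta=x^\beta .
\]
If triangles of sides $y_i$ cover $A$, then $\sigma(A)\le\sum y_i^\beta\le(\sum y_i)^\beta$, which gives the second claim.
\end{proof}

Let $G(a)=a^{1/\beta}-a$ for $0\le a\le1$. This function is concave. Comparing $a^{1/\beta-1}$ with its tangent at $a=1$, we find that
\begin{equation}\label{glower}
G(a)\ge(1-1/\beta)\,a(1-a)\ge\tfrac13a(1-a).
\end{equation}
For $A\subseteq W_n$, let $\Var_k(A)$ be the variance of $\sigma(A_\omega)$ as $\omega$ runs over $W_{\min\{k,n\}}$.

\begin{lemma}\label{lemlocal}
For every $\theta>0$ there are $k$ and $C$ such that, for all $n$ and all $A\subseteq W_n$, the number $a=\sigma(A)$ satisfies
\[
a(1-\kappa(A))\le\theta G(a)+C\Var_k(A).
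\]
\end{lemma}
\begin{proof}
For $a$ near $0$ we have $a\le\theta G(a)$, which is enough.

Suppose next that $a$ is near $1$. Take a cover of $A$ whose sides sum to $\kappa(A)\le1$, and let its largest triangle $\Delta(\bb)$ have side $1-g$. Then $1-\kappa(A)\le g$, so we may assume that $g>0$. By Lemma~\ref{lemmass} we have $a\le(1-g)^{\beta-1}$, so $g$ is near $0$. The other triangles have total side at most $g$, so together they contain a proportion at most $g^\beta$ of $W_n$. Choose $i$ with $b_i\ge g/3$, and let $j\le n$ be the least integer with $2^{-j}\le b_i$. A word whose first $j$ letters all differ from $i$ is not contained in $\Delta(\bb)$. These words have proportion $(2/3)^j=2^{-j(\beta-1)}\ge(g/6)^{\beta-1}$. Hence
\[
1-a\ge(g/6)^{\beta-1}-g^\beta .
\]
It follows that $1-\kappa(A)\ll(1-a)^{1/(\beta-1)}$. The exponent exceeds $1$, so by \eqref{glower} we have $a(1-\kappa(A))\le\theta G(a)$ when $a$ is close enough to $1$.

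It remains to treat $\eps\le a\le1-\eps$, where $\eps>0$ depends only on $\theta$. Let $\eta=\frac{\theta}{2}\min_{[\eps,1-\eps]}G$ and $x_0=\eps^{1/(\beta-1)}$, and choose $k$ with $3\cdot2^{-k}\le\eta x_0$. Put
\[
C^{-1}=\min\{\eps(1-\eps),\ 3^{-k}\eta^2\eps^2\}.
\]
There is nothing to prove unless $\Var_k(A)<C^{-1}$. In that case $n>k$, since otherwise the variance would be $a(1-a)$, and $\sigma(A_\omega)\le(1+\eta)a$ for all $\omega\in W_k$. We claim that the set $A\cap\Delta$ of elements of $A$ in a triangle $\Delta=\Delta(\bb)$ of side $x$ satisfies
\begin{equation}\label{frostman}
\sigma(A\cap\Delta)\le(1+\eta)^2ax .
\end{equation}
If $x\le x_0$, this holds because $x^\beta\le ax$. If $x>x_0$, round $\bb$ down to $2^{-k}\ZZ^3$. This gives a triangle $\Delta'$ of level $k$ and side at most $x+3\cdot2^{-k}\le(1+\eta)x$, which contains the prefix of length $k$ of every word in $\Delta$. So $\sigma(A\cap\Delta)\le(1+\eta)a\,\sigma(\Delta')$. By Lemma~\ref{lemmass}, $\sigma(\Delta')$ is at most the side of $\Delta'$, and \eqref{frostman} follows. Summing \eqref{frostman} over a cover of $A$ gives $\kappa(A)\ge(1+\eta)^{-2}\ge1-2\eta$. Thus $a(1-\kappa(A))\le2\eta\le\theta G(a)$.
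\end{proof}

\begin{proof}[Proof of Proposition~\ref{propcomb}]
For the first part, run through $W_n$ in order of decreasing $F$, and add a word to $I$ whenever this leaves $I$ spread. For every $t$, the set $I\cap\{F>t\}$ is then a maximal spread subset of $\{F>t\}$. We apply Lemma~\ref{lemmax} and integrate over $t$.

For the second part, note that
\[
\big(F_\omega(\omega')-\kappa(F_\omega)\big)_+\le\int_0^{F_\omega(\omega')}\big(1-\kappa(\{F_\omega>t\})\big)\,dt,
\]
while $\kappa(F)-\EE_{W_M}F$ is the integral of $\kappa(\{F>t\})-\sigma(\{F>t\})$ over $0\le t\le1$. So it suffices to find $M$ such that every $A\subseteq W_M$, with $a=\sigma(A)$, satisfies
\begin{equation}\label{sets}
\frac1M\sum_{j=0}^{M-1}\EE_{\omega\in W_j}\,\sigma(A_\omega)(1-\kappa(A_\omega))\le\theta(\kappa(A)-a).
\end{equation}
Let $k$ and $C$ be given by Lemma~\ref{lemlocal} for $\theta/2$, and apply that lemma to each $A_\omega$. By concavity, $\EE_{\omega\in W_j}G(\sigma(A_\omega))\le G(a)$. The numbers $v_j=\EE_{\omega\in W_j}\sigma(A_\omega)^2$ are non-decreasing, with $v_0=a^2$ and $v_M=a$, so
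\[
\sum_{j=0}^{M-1}\EE_{\omega\in W_j}\Var_k(A_\omega)=\sum_{j=0}^{M-1}(v_{\min\{j+k,M\}}-v_j)\le ka(1-a)\le3kG(a)
\]
by \eqref{glower}. The left hand side of \eqref{sets} is therefore at most $(\theta/2+3kC/M)G(a)$. By Lemma~\ref{lemmass} we have $G(a)\le\kappa(A)-a$, so \eqref{sets} holds for any $M\ge6kC/\theta$.
\end{proof}

\end{document}
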